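\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Sph{\mathbb S^{n-1}}
\def\S{\Sigma}
\def\O{\Omega}
\def\p{\partial}
\def\n{\nabla}
\def\vp{\varphi}
\def\vt{\vartheta}
\def\ve{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\cal{\mathcal}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Total mean curvature of a convex boundary]{A sharp upper bound for the total mean curvature of a convex boundary under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
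Consider a compact $n$-dimensional Riemannian manifold with Ricci curvature at least $(n-1)k\ge0$ and boundary principal curvatures at least $c>0$. We prove that the total mean curvature of its boundary is at most that of the corresponding geodesic ball in the space form, with equality only for the ball, provided that $nc^2\ge C_0(k+c^2)\log n$ for an absolute constant $C_0$. In high dimensions this covers the Euclidean ball and every spherical cap whose radius is below $\pi/2$ by at least a constant times $\sqrt{\log n/n}$. Sharp bounds for the boundary area and the volume follow, and at most finitely many Steklov eigenvalues can lie below those of the ball. The proof combines a time change of the Laplacian by a function of the distance to the boundary with an entropy inequality for the heat flow issuing from the normal geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(\O^n,g)$ is a compact connected Riemannian manifold of dimension $n\ge3$ with nonempty smooth boundary $\S$. We write $\nu$ for the outward unit normal, $h$ for the second fundamental form and $H=\tr h$. A Steklov eigenvalue is a number $\sigma$ for which the problem
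\[
\Delta f=0\ \text{ in }\O,\qquad \p_\nu f=\sigma f\ \text{ on }\S
\]
has a nonzero solution. The eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ obey Weyl's law
\begin{equation}\label{weyl}
\sigma_j\sim c_n\,(j/|\S|)^{1/(n-1)},\qquad j\to\infty,
\end{equation}
with $c_n$ depending only on $n$; see \cite{GP17}.

We study manifolds satisfying
\begin{equation}\label{curv}
\Ric_g\ge(n-1)k\,g,\qquad h\ge c\,g_\S,\qquad\text{where } k\ge0,\ c>0 .
\end{equation}
The model is the geodesic ball $\mathbb B_{k,c}$ with $h=c\,g_\S$ in the simply connected space form of curvature $k$. Its boundary is a round sphere of radius $(k+c^2)^{-1/2}$.

\subsection{Sharp upper bound for the total mean curvature}\

For $k=0$, Escobar \cite{Esc97} proved that $\sigma_1>c/2$. Guided by the two-dimensional case \cite{Pay70,Esc97}, he conjectured \cite{Esc99} that $\sigma_1\ge c$, the value for the ball. Xia and Xiong \cite{XX24} proved this under nonnegative sectional curvature, using a weight built from the distance to $\S$. Under the Ricci bound alone the conjecture was disproved by Sun--Wang--Wang \cite{SWW26} and Girouard--H\'eli\`ere \cite{GH26}. So the ball is not extremal at the bottom of the spectrum. By \eqref{weyl}, its extremality at the top of the spectrum is a question about $|\S|$, on which X.~Wang made two conjectures.

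\medskip

\noindent{\bf Wang's Conjectures \cite{Wan21}.} If either $\Ric_g\ge0$ and $h\ge g_\S$, or $\Ric_g\ge(n-1)g$ and $h\ge0$, then $|\S|\le|\Sph|$.

\medskip

These are the two ends of the family \eqref{curv}. Under the corresponding sectional curvature bounds they follow from the Gauss equation and Bishop's theorem; for Alexandrov spaces see Petrunin \cite{Pet07}. A lower Ricci bound on $\O$, however, gives no lower curvature bound on $\S$. In dimension three, Wang proved the first conjecture, and the second up to a factor $2$, by combining a lower bound for the first Laplace eigenvalue of $\S$ with Hersch's inequality. The sharp eigenvalue bound which this method would need for the second conjecture is false \cite{LZ26}. Hang and Wang \cite{HW09} proved rigidity when $\S$ is a round sphere, and Yan and Zhu \cite{YZ26} proved that a complete manifold satisfying \eqref{curv} is compact.

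We estimate $\int_\S H\,da$, which dominates $(n-1)c|\S|$. The upper bounds of Shi--Tam \cite{ST02} and Miao--Wang \cite{MW16} for this integral depend on an isometric embedding of $\S$ in a Euclidean space. Ours involves only $n$, $k$ and $c$.

\begin{thm}\label{thm1}
There is an absolute constant $C_0$ with the following property. Let $(\O^n,g)$ satisfy \eqref{curv}, and assume that
\begin{equation}\label{range}
nc^2\ge C_0\,(k+c^2)\log n .
\end{equation}
Then
\[
\int_\S H\,da\le (n-1)\,c\,(k+c^2)^{-\frac{n-1}2}\,|\Sph| ,
\]
and equality holds only if $\O$ is isometric to $\mathbb B_{k,c}$.
\end{thm}

For $k=0$, condition \eqref{range} only asks that $n$ be large. For $k>0$ it allows the boundary to be almost totally geodesic, and the theorem takes the following form.

\begin{thm}\label{thm2}
There are absolute constants $n_0$ and $C_1$ such that the following holds for $n\ge n_0$ and $c\ge C_1\sqrt{\log n/n}$. Among compact connected $n$-manifolds with $\Ric_g\ge(n-1)g$ and $h\ge c\,g_\S$, the spherical cap of radius $\operatorname{arccot}c$ is the unique maximizer of the total mean curvature.
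\end{thm}

The proof has three ingredients. The first is a time change of the Laplacian which turns the model into a half-cylinder over $\Sph$. As in \cite{XX24}, it is built from the distance to $\S$, but only the Laplacian of the distance enters. The defect in the Laplacian comparison is a measure $D$, whose size we record by a number $\vt>0$. This measure appears as additional positive curvature.

The second ingredient is the heat flow started from the normal geodesics of $\S$ rather than from points. On the model it is exactly the heat flow of $\Sph$, so that one dimension has been removed. In general its derivative along the normal geodesics does not vanish, and we estimate it in terms of $\vt$.

The third is to stop this flow at a random time, chosen so that on the model it becomes $e^{z\cos\theta}$ up to normalization. Bochner's formula then gives an entropy inequality with no loss on the model. Under the normalization $k+c^2=1$, the additional curvature yields a gain of order $nc^2\min(1,\vt)$, while all the errors are of order $\log(1+\vt)$.

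Several of the tools are known. Curvature under time change was studied by Han--Sturm \cite{HS19}. The use of entropy and Fisher information to measure volume goes back to Ni \cite{Ni04} and Colding \cite{Col12}; differentiation in the base point is used by Bamler \cite{Bam20} and Ge \cite{Ge26}. The random time is that of Hartman--Watson \cite{HW74} and Pitman--Yor \cite{PY81}.

\subsection{Area, volume and the Steklov spectrum}\

Theorem~\ref{thm1} gives a Bishop theorem for manifolds with convex boundary. It also shows that the comparison proposed by Escobar for $\sigma_1$ is correct for all but finitely many eigenvalues.

\begin{thm}\label{thm3}
Let $(\O^n,g)$ satisfy \eqref{curv} and \eqref{range}, and suppose that it is not isometric to $\mathbb B_{k,c}$. Then
\[
|\S|<|\p\mathbb B_{k,c}|,\qquad |\O|<|\mathbb B_{k,c}|,
\]
and $\sigma_j(\O)>\sigma_j(\mathbb B_{k,c})$ for all sufficiently large $j$.
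\end{thm}

\begin{rem}
These results fall short of Wang's conjectures in full. Condition \eqref{range} excludes finitely many dimensions when $k=0$, and it always excludes the endpoint $c=0$. We have not computed $C_0$.
\end{rem}

In Section~\ref{sec2} we introduce the time change and derive the integral inequalities attached to it. Section~\ref{sec3} treats the heat flow from the normal geodesics, and Section~\ref{sec4} the entropy inequality. The theorems are proved in Section~\ref{sec5}.

\section{Distance function to the boundary and integral formulas}\label{sec2}

We rescale so that $k+c^2=1$, and put
\[
\kappa=n-2,\qquad \beta=\kappa c,\qquad \Lambda=\beta^2/\kappa,\qquad
\cal H=\frac1{(n-1)c}\int_\S H\,da\ \ge|\S| .
\]
By \eqref{range}, $n\ge\Lambda\ge\frac13C_0\log n$. Hence $n$ and $\Lambda$ may be taken larger than any given absolute constant; in particular $\beta^2\ge n$. The symbols $\lesssim$ and $\asymp$ and the letter $C$ involve absolute constants only.

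Let $\sn$ solve $\sn''+k\sn=0$ with $\sn0=0$ and $\sn'0=1$. The radius $R$ of the model satisfies $\sn R=1$ and $\sn'R=c$. Let $r=R-\operatorname{dist}(\cdot,\S)$. By Kasue's theorem \cite{Kas83}, $r\ge0$, and $r$ vanishes somewhere only if $\O$ is isometric to $\mathbb B_{k,c}$. \emph{We assume from now on that $\O$ is not isometric to $\mathbb B_{k,c}$}, so that $r>0$. The goal is to prove that $\cal H<|\Sph|$.

\subsection{The time change}\

For $\omega\in\S$, the \emph{segment} $\gamma_\omega$ is the inward normal geodesic from $\omega$ to its cut point. Almost every $x\in\O$ lies on exactly one segment, whose foot we call $\pi(x)$. By the Heintze--Karcher comparison \cite{HK78},
\[
dv=\sn^{n-1}(r)\,j\,dr\,da,
\]
where $j=1$ on $\S$ and $j$ is nondecreasing in $r$ along each segment. We set $j=0$ beyond the cut point. Define
\[
\tilde g=\frac{g}{\sn^2r},\qquad L=\sn^2(r)\,\Delta,\qquad V=\int_\O\frac{dv}{\sn^2r},\qquad
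d\mu=\frac{dv}{V\sn^2r},\qquad d\mu_\S=\frac{da}V .
\]
Then $\mu$ is a probability measure and $L$ is the weighted Laplacian of $(\tilde g,\mu)$. Unless otherwise stated, gradients, Hessians and lengths refer to $\tilde g$, divergences to $\mu$, and $\|\cdot\|$ is the norm of $L^2(\mu)$.

The function $s=-\int_r^R dt/\sn t$ is a $\tilde g$-arclength parameter on the segments, which are $\tilde g$-geodesics. A subscript $s$ denotes differentiation along them. Put $b=\kappa\sn'r$. Then
\[
(\log\sn^\kappa r)_s=b,\qquad \beta\le b\le\kappa,\qquad b|_\S=\beta,\qquad b_s=b^2/\kappa-\kappa\in[-\kappa,0].
\]
We have $d\mu=\varpi\,ds\,d\mu_\S$ with $\varpi=j\sn^\kappa r$. Define the nonnegative measure $D$ and the number $\vt$ by
\[
dD=\sn^\kappa(r)\,d_sj\;d\mu_\S,\qquad \vt=\beta^{-2}\int b\,dD>0,
\]
where $d_sj$ includes the jump of $j$ at the cut point. Note that $D(\O)\le\beta\vt$. Integration by parts on each segment gives
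\begin{equation}\label{ibp}
\int_\O(\vp_s+b\vp)\,d\mu+\int\vp\,dD=\int_\S\vp\,d\mu_\S .
\end{equation}
Here $\vp$ need only be bounded and uniformly Lipschitz along the segments, with $D$ regarded as a measure on their disjoint union. In particular $Ls=b+D$ in the sense of distributions, and $\mu_\S(\S)=\int b\,d\mu+D(\O)\ge\beta$. If $\vp=0$ on $\S$, then \eqref{ibp} applied to $\vp^2$ gives $\beta\|\vp\|^2+\int\vp^2dD\le2\|\vp\|\|\vp_s\|$, so
\begin{equation}\label{hardy}
\|\vp\|\le\frac2\beta\|\vp_s\|,\qquad
\int\vp^2\,dD\le\min\Big(\frac{\|\vp_s\|^2}\beta,\ 2\|\vp\|\,\|\vp_s\|\Big).
\end{equation}

With $\phi=\log\sn r$, the Bakry--\'Emery tensor of $L$ is $\Ric_L=\Ric_g+(L\phi)\tilde g-\kappa\,d\phi^2$. We have $d\phi=\kappa^{-1}b\,ds$, $L\phi=\kappa^{-1}(b^2+b_s+bD)$ and $k\sn^2r=1-b^2/\kappa^2$. Therefore
\begin{equation}\label{ric}
\Ric_L\ \ge\ \Big(\kappa+\frac{b}{\kappa}D\Big)\tilde g-\frac{b^2}\kappa\,ds^2\ \ge\ -b_s\,\tilde g\ \ge\ 0 .
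\end{equation}
For $(\tilde g,\mu)$, the boundary has second fundamental form $\tilde h=h-c\,g_\S\ge0$ and weighted mean curvature $H_L=H-c\ge\beta$.

\begin{rem}
The coefficient $\sn^2r$ is Lipschitz, and smooth near $\S$. The solutions of the elliptic and parabolic equations used below are therefore of class $W^{3,p}$ in the space variable for all $p<\infty$. Their $\tilde g$-Hessians are bounded and defined off the cut locus. Bochner's formula for $L$ follows from the one for $g$ by the Leibniz rule, and the only second derivative of $r$ that occurs is the measure $\Delta r$. So the formula holds in the sense of distributions, as does the weighted Reilly formula \cite{MD10} obtained by integrating it. No smoothing of $r$ is needed.
\end{rem}

\subsection{Two integral inequalities}\

\begin{lem}\label{lem-reilly}
Let $v\in W^{3,p}(\O)$ for all $p<\infty$, and suppose that $v$ or $\p_\nu v$ is constant on $\S$. Then
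\begin{equation}\label{reilly}
\|\n^2v\|^2+\int_\S\big(H-(n-1)c\big)(\p_\nu v)^2\,d\mu_\S\le\|Lv-b\|^2+\beta^2\vt .
\end{equation}
Moreover, with $V_0=\int_{-\infty}^0\sn^\kappa r\,ds$,
\begin{equation}\label{HV}
\cal H\le(1+\vt)^3\,V/V_0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{ric}, $\Ric_L(\n v,\n v)\ge-b_s(2v_s-1)$. The term $2\int_\S\p_\nu v\,\Delta_\S v$ in Reilly's formula vanishes, and $\tilde h\ge0$. Hence
\begin{align*}
\|\n^2v\|^2+\int_\S H_L(\p_\nu v)^2d\mu_\S
&\le\int_\O\big((Lv)^2+2\n b\cdot\n v-b_s\big)d\mu\\
&=\|Lv-b\|^2-\int_\O(b^2+b_s)\,d\mu+2\beta\int_\S\p_\nu v\,d\mu_\S .
\end{align*}
By \eqref{ibp}, $\int(b^2+b_s)d\mu=\beta\mu_\S(\S)-\beta^2\vt$. Since $2\p_\nu v-1\le(\p_\nu v)^2$ and $H_L-\beta=H-(n-1)c$, we get \eqref{reilly}.

The Neumann problem $Lv=b+D(\O)$, $\p_\nu v=1$ is solvable. For its solution, \eqref{reilly} gives $\int_\S(H-(n-1)c)\,d\mu_\S\le\beta^2(\vt^2+\vt)$. As $(n-1)c\,\mu_\S(\S)\ge\beta^2$, it follows that $\cal H\le(1+\vt)^2|\S|$.

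Finally, $\vp=\sn^{-\kappa}(r)\int_{-\infty}^s\sn^\kappa r\,ds$ satisfies $\vp_s+b\vp=1$ and $0\le\vp\le1/\beta$. So \eqref{ibp} gives $V_0|\S|/V\le1+\vt$.
\end{proof}

\begin{lem}\label{lem-trace}
Let $\vp$ be Lipschitz on $\O$, with mean value $\vp_\S$ over $\S$. Then
\[
(\Lambda-1)\|\vp-\vp_\S\|^2+\frac1\kappa\int b\,(\vp-\vp_\S)^2dD\le3\|\n\vp\|^2 .
\]
In particular, the first nonzero Neumann eigenvalue of $-L$ is at least $1$.
\end{lem}

\begin{proof}
Assume $\vp_\S=0$. Since $V\|\n\vp\|^2$ is the Dirichlet energy for $g$, Escobar's bound $\sigma_1>c/2$ \cite{Esc97} reads $c\int_\S\vp^2d\mu_\S\le2\|\n\vp\|^2$. Apply \eqref{ibp} to $b\vp^2/\kappa$, and use
\[
\kappa^{-1}\big((b_s+b^2)\vp^2+2b\vp\vp_s\big)\ge(b^2/\kappa-1)\vp^2-\vp_s^2.\qedhere
\]
\end{proof}

\subsection{A rough bound}\

A counterexample to Theorem~\ref{thm1} cannot be very collapsed.

\begin{lem}\label{lem-rough}
Suppose that $\cal H\ge|\Sph|$. Then $\vt\le32n^5$, and every $\tilde g$-ball of radius $1$ centered on $\S$ has $\mu$-measure at least $(32n^5)^{-1}(2n^2)^{-n}$.
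\end{lem}

\begin{proof}
In this proof all metric notions refer to $g$. Fix an interior point $p$, and let $d=\operatorname{dist}(p,\cdot)$. By strict convexity, minimizing geodesics from $p$ to $\S$ stay in the interior until they meet $\S$ transversally. So $d|_\S$ is semiconcave, and $q=\p_\nu d=(1-|\n_\S d|^2)^{1/2}$ is bounded away from $0$.

Where $d$ is smooth, the identities $\n^2d(\n d,\nu)=0$ and $\Delta d=\Delta_\S d+Hq+\n^2d(\nu,\nu)$ give
\[
\dv_\S\Big(\frac{\n_\S d}{q}\Big)=\frac{\Delta d}q-H-\frac{h(\n_\S d,\n_\S d)}{q^2}
\le\frac{n-1}{qd}-H-c\,(q^{-2}-1).
\]
The left side is an elliptic operator applied to $d|_\S$. By Calabi's upper barriers, the inequality holds wherever $d|_\S$ is twice differentiable. By semiconcavity and ellipticity, the singular part of the divergence is nonpositive. We may therefore integrate over $\S$. With $N=\int_\S(qd)^{-1}da$, this gives
\[
\int_\S H\,da\le(n-1)N,\qquad c\int_\S q^{-2}da\le(n-1)N .
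\]
H\"older's inequality says that $N^3\le(\int_\S q^{-2})^2\int_\S qd^{-3}$. Since $c^{-2}\le n$, we obtain
\[
\cal H\le n^4\int_\S q\,d^{-3}\,da .
\]

The Bishop--Gromov comparison along the geodesics from $p$ gives
\[
\int_\S q\,d^{1-n}da\le|\Sph|\le\cal H,\qquad \int_{\S\cap\{d\le n^2\}}q\,d\;da\le n\,|B(p,n^2)| .
\]
Splitting $\S$ at $d=1/2$ and $d=n^2$, we find
\[
\cal H\le n^4\big(2^{4-n}\cal H+16n\,|B(p,n^2)|+n^{-6}\cal H\big).
\]
As $n$ is large, $\cal H\le32n^5|B(p,n^2)|$. By continuity this also holds for $p\in\S$.

Since $V\ge|\O|$, we get $\vt\le D(\O)\le|\S|/V\le32n^5$. For $p\in\S$, the $\tilde g$-ball of radius $1$ contains $B(p,1/2)$, because $\sn r\ge1/2$ there. The second claim now follows from $|B(p,1/2)|\ge(2n^2)^{-n}|B(p,n^2)|$ and $V\le|\S|/\beta\le\cal H$.
\end{proof}

\section{Heat flow from the normal segments}\label{sec3}

\subsection{Gradient estimates}\

Let $P_\tau$ and $Q_\tau$ be the Neumann and Dirichlet heat semigroups of $L$, and let $p_\tau$ be the kernel of $P_\tau$ with respect to $\mu$. For Lipschitz $\vp$ we have
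\begin{align}
|\n P_\tau\vp|&\le P_\tau|\n\vp|,\label{gradN}\\
|\n Q_\tau\vp|-\theta Q_\tau\vp&\le P_\tau(|\n\vp|-\theta\vp)\qquad\text{if }\vp|_\S=0,\ 0\le\theta\le\beta.\label{gradD}
\end{align}
Indeed, by \eqref{ric} both left sides are weak subsolutions of the heat equation. Their outward derivatives are nonpositive. For \eqref{gradN} this is because $\tilde h\ge0$. For \eqref{gradD} it is because $w=Q_\tau\vp$ has $w=Lw=0$ on $\S$, so that $\p_\nu|\n w|=-H_L|\p_\nu w|$. The maximum principle gives both inequalities.

The usual semigroup interpolation \cite[Sections 5.5 and 5.6]{BGL14} turns \eqref{gradN} into the reverse logarithmic Sobolev inequality and F.-Y.~Wang's Harnack inequality. For $\vp\ge0$ they read
\begin{gather}
\tau|\n P_\tau\vp|^2\le P_\tau\vp\,\big(P_\tau(\vp\log\vp)-P_\tau\vp\log P_\tau\vp\big),\label{rlsi}\\
(P_\tau\vp)^2(x)\le P_\tau(\vp^2)(x')\exp\big(\operatorname{dist}_{\tilde g}(x,x')^2/2\tau\big).\label{harnack}
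\end{gather}
Similarly, the derivative of $P_t((Q_{\tau-t}\vp)^2)$ in $t$ is $2P_t|\n Q_{\tau-t}\vp|^2$. Hence \eqref{gradD} with $\theta=0$ gives
\begin{equation}\label{rpoinc}
(Q_\tau\vp)^2+2\tau|\n Q_\tau\vp|^2\le P_\tau(\vp^2).
\end{equation}

Let $\lambda=\pi_*\mu$, and write $\mu=\int_\S\mu_\omega\,d\lambda(\omega)$, where $\mu_\omega$ is the probability measure on $\gamma_\omega$ proportional to $\varpi\,ds$. Our main object is
\[
u_\tau(\omega,x)=\int p_\tau(x,x')\,d\mu_\omega(x') .
\]
For fixed $\omega$, this is the heat flow started from $\mu_\omega$. For fixed $x$, it is the density with respect to $\lambda$ of the image of $p_\tau(x,\cdot)\mu$ under $\pi$. In particular $\int u_\tau\,d\lambda=1$. For a function $\vp(\omega,x)$ we write
\[
[\vp]_\tau=\int_\S\vp\,u_\tau\,d\lambda,\qquad \<\vp\>_\tau=\int_\O[\vp]_\tau\,d\mu .
\]
All space derivatives act on $x$, with $\omega$ fixed. In this section $f=\log u_\tau$.

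\begin{lem}\label{lem-u}
For every unit tangent vector $\xi$, and every Lipschitz function $\vp$ vanishing on $\S$,
\begin{gather}
[(\xi\cdot\n f)^4]_\tau\lesssim\tau^{-2},\label{mom}\\
\beta^2\int_\O\vp^2u_\tau\,d\mu\le4\int_\O|\n\vp|^2u_\tau\,d\mu.\label{hardyu}
\end{gather}
If $\cal H\ge|\Sph|$, then for $x\in\S$,
\begin{equation}\label{mix}
\|u_\tau(\cdot,x)-1\|_{L^1(\lambda)}^2\le e^{n^2-\tau}.
\end{equation}
\end{lem}

\begin{proof}
Fix $x$, and let $\zeta=\xi\cdot\n_x\log p_\tau(x,\cdot)$. Applying \eqref{rlsi} to the indicator of $\{\pm\zeta>t\}$ shows that this set has measure at most $e^{-\tau t^2}$ under $p_\tau(x,\cdot)\mu$. Since $\xi\cdot\n f$ is the conditional expectation of $\zeta$ given $\pi$, we get \eqref{mom}.

Let $w=Q_\tau(\vp^2)\ge0$. By \eqref{gradD} and integration by parts on $\gamma_\omega$,
\[
\int_\O(|\n\vp^2|-\beta\vp^2)u_\tau\,d\mu\ge\int(|\n w|-\beta w)\,d\mu_\omega\ge-\int(w_s+bw)\,d\mu_\omega\ge0 .
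\]
The Cauchy--Schwarz inequality gives \eqref{hardyu}.

Finally, \eqref{harnack} and Lemma~\ref{lem-rough} give $\|p_1(x,\cdot)\|^2\le64n^5(2n^2)^n\le e^{n^2-2}$. By Lemma~\ref{lem-trace}, $\|p_\tau(x,\cdot)-1\|^2\le e^{n^2-2\tau}$ for $\tau\ge1$. This implies \eqref{mix}, which is trivial for $\tau\le1$.
\end{proof}

\subsection{The derivative along the segments}\

On the model, $f_s=0$. In general we set
\[
F(\tau)=\<f_s^2\>_\tau,\qquad F^*(\tau)=\<(|f_s|-\beta/4)_+^2\>_\tau,\qquad \vt_1=\min(1,\vt).
\]

\begin{prop}\label{prop-radial}
We have $F(\tau)\lesssim\vt_1\beta^2$ for $\tau\ge\beta^{-2}$, and
\[
\int_0^{\beta^{-2}}F\,d\tau+\int_0^\infty F^*\,d\tau\lesssim\log(1+\vt).
\]
\end{prop}

\begin{proof}
By \eqref{mom}, $F\lesssim1/\tau$ and $F^*\lesssim(\beta\tau)^{-2}$. Also $F^*\le F$. It therefore suffices to prove
\begin{gather}
F(\tau)\lesssim\vt\beta/\sqrt\tau\qquad\text{for }\tau\le\beta^{-2},\label{short}\\
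F(\tau)\lesssim\vt/\tau\quad\text{and}\quad F^*(\tau)\lesssim\vt(\beta\tau)^{-2}\qquad\text{for }\tau\ge\beta^{-2}.\label{long}
\end{gather}

\smallskip
\noindent\emph{Step 1. Regularizing $s$.} For $\alpha\ge0$, solve $Lv=b+\alpha(v-s)$ with $v=0$ on $\S$. Put $\psi=v-s$, $X=\n v$ and $E=\n^2v$. Then $L\psi=\alpha\psi-D$, so
\[
e:=\|\n\psi\|^2+\alpha\|\psi\|^2=\int\psi\,dD .
\]
By \eqref{hardy}, $\int\psi^2dD\le e/\max(\beta,\sqrt\alpha)$. The Cauchy--Schwarz inequality and \eqref{reilly} now give
\begin{equation}\label{psi}
e\le\frac{\beta\vt}{\max(\beta,\sqrt\alpha)},\qquad \|E\|^2\le\vt(\beta^2+\beta\sqrt\alpha).
\end{equation}
If $\alpha=0$, then $|X|\le1$. Indeed, $s\le v\le0$ gives this on $\S$, and \eqref{ric} gives $\frac12L|X|^2\ge-b_s(|X|^2-|X|)$, which is nonnegative where $|X|>1$.

\smallskip
\noindent\emph{Step 2. Short times.} Fix $\tau\le\beta^{-2}$ and take $\alpha=1/\tau$. Let $\vp(\omega,x)$ be smooth, vanish for $x$ near $\S$, and satisfy $\<\vp^2\>_\tau\le1$. Put $\vp_t=Q_{\tau-t}\vp$. By \eqref{rpoinc},
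\[
\<\vp_t^2\>_t\le1,\qquad \<|\n\vp_t|^2\>_t\le\frac1{2(\tau-t)},\qquad 0\le t<\tau .
\]
At $t=0$ the bracket means that we set $\omega=\pi(x)$ and integrate against $\mu$.

Consider $J(t)=\<X\cdot\n\vp_t+b\vp_t\>_t$. We have $\dv X=b+\alpha\psi$. On $\S$ the functions $L\vp_t$, $X\cdot\n u_t$, $\psi$ and $\n\vp_t\cdot\n u_t$ all vanish. Integrating by parts,
\begin{align}
J'(t)&=-\iint\big(\n\vp_t\cdot\n(X\cdot\n u_t+\alpha\psi u_t)+\n u_t\cdot\n(X\cdot\n\vp_t+b\vp_t)\big)\,d\mu\,d\lambda\notag\\
&=-\big\<2E(\n\vp_t,\n f)+\alpha\n\psi\cdot\n\vp_t+b_s\vp_tf_s\big\>_t.\label{comm}
\end{align}
At the endpoints, using \eqref{ibp} for the second formula,
\[
J(\tau)=-\<\vp\,(f_s+\n\psi\cdot\n f+\alpha\psi)\>_\tau,\qquad
J(0)=\<\n\psi\cdot\n\vp_0\>_0-\int\vp_0\,dD .
\]
By \eqref{hardy}, $\int\vp_0^2\,dD\lesssim\tau^{-1/2}$. Since $E$ and $\psi$ do not depend on $\omega$, \eqref{mom} gives $\<|E\n f|^2\>_t\lesssim\|E\|^2/t$ and $\<(\n\psi\cdot\n f)^2\>_t\lesssim\|\n\psi\|^2/t$. We integrate \eqref{comm}, use $\int_0^\tau(t(\tau-t))^{-1/2}dt\lesssim1$, and take the supremum over $\vp$. The result is
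\[
\sqrt{F(\tau)}\lesssim\frac{\|\n\psi\|}{\sqrt\tau}+\frac{\|\psi\|}\tau+\frac{D(\O)^{1/2}}{\tau^{1/4}}+\|E\|+n\int_0^\tau\sqrt F\,dt .
\]
By \eqref{psi}, the first four terms are $\lesssim\sqrt{\vt\beta}\,\tau^{-1/4}$. As $n\tau\le1$, Gronwall's lemma gives \eqref{short}.

\smallskip
\noindent\emph{Step 3. Long times.} Now take $\alpha=0$ and let $\eta=X\cdot\n f$, which vanishes on $\S$. The computation \eqref{comm} says that, weakly,
\[
(\p_\tau-L)(\eta u_\tau)=-2\dv(E\n u_\tau)+b_s(\eta-\n\psi\cdot\n f)u_\tau .
\]
For $\theta\in\{0,\beta/8\}$, let $G_\theta=\<(|\eta|-\theta)_+^2\>_\tau$, and let $\mathbf 1$ be the indicator of $\{|\eta|>\theta\}$. Since $-n\le b_s\le0$,
\[
G_\theta'\le\big\<\big(-2|\n\eta|^2+4|E\n f|\,|\n\eta|+2n(|\eta|-\theta)\,|\n\psi\cdot\n f|\big)\mathbf 1\big\>_\tau .
\]
By \eqref{hardyu}, $\beta^2G_\theta\le4\<|\n\eta|^2\mathbf 1\>_\tau$. Using $n\le\beta^2$, we get
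\[
G_\theta'\le-\tfrac18\beta^2G_\theta+C\big\<\big(|E\n f|^2+\beta^2(\n\psi\cdot\n f)^2\big)\mathbf 1\big\>_\tau .
\]
By \eqref{mom} and \eqref{psi}, the last term is $\lesssim\vt\beta^2/\tau$. For $\theta=\beta/8$ it is also $\lesssim\vt/\tau^2$, because $\mathbf 1\le64\eta^2/\beta^2$ and $|X|\le1$. By Step 2 and \eqref{psi}, $G_\theta(\beta^{-2})\lesssim\vt\beta^2$. Hence $G_0\lesssim\vt/\tau$ and $G_{\beta/8}\lesssim\vt(\beta\tau)^{-2}$ for $\tau\ge\beta^{-2}$. Finally,
\[
F\le2G_0+2\<(\n\psi\cdot\n f)^2\>_\tau,\qquad F^*\le2G_{\beta/8}+C\beta^{-2}\<(\n\psi\cdot\n f)^4\>_\tau .
\]
Since $|\n\psi|\le2$ and $\|\n\psi\|^2\le\vt$, this proves \eqref{long}.
\end{proof}

\section{An entropy inequality}\label{sec4}

\subsection{A random time}\

For $y\in\R$ write $z=e^y$ and $\ell=n+z$. Let $\bar U$ be the mean of $e^{zx_1}$ over $\Sph$, and put
\[
\bar K=\p_y\log\bar U,\qquad B=\kappa+2\bar K,\qquad \cal B=\p_y^2+B\,\p_y .
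\]
We have $\bar U_{yy}+\kappa\bar U_y=z^2\bar U$, that is, $\bar K_y+\bar K^2+\kappa\bar K=z^2$. Also $\bar U=\prod_i(1+z^2/j_i^2)$, where the $j_i$ are the positive zeros of the Bessel function $J_{\kappa/2}$. This gives $0\le\bar K_y\le2\bar K$, and therefore
\begin{equation}\label{Kbar}
z^2/\ell\le\bar K\le\min(z,z^2/\kappa),\qquad B\asymp\ell,\qquad 0\le B_y\le4\bar K .
\end{equation}

Let $Y$ be the diffusion $dY=\sqrt2\,dW+B(Y)\,dt$ started at $y$, and let $T$ be the time at which it reaches $+\infty$. Its Green function at a point $y'\ge y$ is $w_1(y')$, and at a point $y'<y$ it is $w_1(y)\exp(-\int_{y'}^yB)$, where
\[
w_1(y)=\int_y^\infty\exp\Big(-\int_y^{y'}B\Big)dy'\asymp\frac1\ell .
\]
In particular $T<\infty$. For $\vp\ge0$, the Markov property gives $\int_{y_0}^\infty w_1\,\E_y\vp(T)\,dy\le\E_{y_0}\int_0^T\vp(T-t)\,dt$. Hence
\begin{equation}\label{occ}
\int_\R\E_y\vp(T)\,\frac{dy}\ell\lesssim\int_0^\infty\vp(\tau)\,d\tau .
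\end{equation}

\begin{lem}\label{lem-T}
\begin{enumerate}
\item For every $p>0$, $\E_yT^{-p}\le C_p\,\ell^p$. For $y\le0$, $\E_ye^{-T}\le e^{y/2n}$. As $y\to\infty$, $zT\to1/2$ in $L^1$.
\item There is a random variable $\Xi$ such that $\p_y\E_y\vp(T)=\E_y(\vp(T)\,\Xi)$ for all bounded $\vp$, and $\E_y\Xi^4\lesssim M^2$. Here $M=\ell$ for $y>-2$, and $M=n/|y|$ for $y\le-2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Below $y+1$ the drift is $\lesssim\ell$. So $\mathbb P(T<t)\le e^{-1/(16t)}$ for $t\le1/(C\ell)$, which gives the first claim. The second holds because $\cal Be^{y/2n}\le e^{y/2n}$ for $y\le0$. For the third, It\^o's formula gives
\[
T=\int_y^\infty\frac{dy'}{B}+\int_0^T\frac{B_y}{B^2}(Y)\,dt-\sqrt2\int_0^T\frac{dW}{B(Y)} .
\]
The first term is asymptotic to $1/2z$. By the formula for the Green function, the other two are $O(z^{-3/2})$ in $L^1$.

(2) We use Bismut's formula with the cutoff of Thalmaier--Wang \cite{TW98}. Let $d=\max(1,-y/2)$. On $[y-d,y+d]$ we have $d^{-2}+B/d+B_y\lesssim M$, by \eqref{Kbar}. Put
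\[
\zeta(y')=\cos\frac{\pi(y'-y)}{2d},\qquad A_t=\int_0^t\zeta(Y)^{-2}dt,\qquad a_t=(1-MA_t)_+ .
\]
Then $\zeta^2\cal B(\zeta^{-4})\lesssim M\zeta^{-4}$. So, measured in the clock $A$, the process stays in the interval and $\E\,\zeta(Y)^{-4}\lesssim1$ up to time $1/M$. The path $Y_t+\ve a_t$ starts at $y+\ve$ and merges with $Y$ before $T$. By Girsanov's theorem we may take $\Xi=2^{-1/2}\int(B_y(Y)a_t-\dot a_t)\,dW$. Now $\int(B_ya_t)^2dt\lesssim M$, and $\int\dot a_t^2\,dt=M^2\int_0^{1/M}\zeta^{-2}dA$ has $L^2$ norm $\lesssim M$. The Burkholder--Davis--Gundy inequality completes the proof.
\end{proof}

From now on,
\[
u(y,\omega,x)=\E_y\,u_T(\omega,x),\qquad U=\bar Uu,\qquad f=\log U,\qquad K=f_y,\qquad K^\circ=K-\bar K ,
\]
and $[\,\cdot\,]$ and $\<\,\cdot\,\>$ are the averages formed with $u$. All negative moments of $T$ are finite, so $u$ has the same regularity in $x$ as $u_\tau$. It satisfies the Neumann condition and $\cal Bu+Lu=0$. Equivalently,
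\begin{equation}\label{eqU}
U_{yy}+\kappa U_y+LU=z^2U .
\end{equation}
On the model, $U=e^{z\cos\theta}$, where $\theta$ is the angle between $\omega$ and $\pi(x)$; see \cite{HW74}.

Differentiating $\int u\,d\lambda=1$ gives
\begin{equation}\label{means}
[K^\circ]=0,\qquad[\n f]=0,\qquad[\n^2f]=-[df\otimes df].
\end{equation}
Jensen's inequality, \eqref{mom} and Lemma~\ref{lem-T} give, for unit $\xi$,
\begin{equation}\label{mom2}
[(\xi\cdot\n f)^4]\lesssim\ell^2,\qquad[(K^\circ)^4]\lesssim M^2 .
\end{equation}

\subsection{The entropy and Bochner's formula}\

We subtract from the entropy its value on the model, and set
\[
\Psi(y)=\<\log u\>-(\bar K-\log\bar U).
\]
For the fixed manifold $\O$, the kernel $p_\tau$ is $O(\tau^{-n/2})$ as $\tau\to0$ and tends to $1$ exponentially as $\tau\to\infty$. By convexity and Lemma~\ref{lem-T}(1), $\Psi\to0$ as $y\to-\infty$ and $\Psi=O(y)$ as $y\to+\infty$.

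\begin{lem}\label{lem-limit}
We have $\displaystyle\liminf_{y\to\infty}\Psi\ge\log\frac V{V_0|\Sph|}$.
\end{lem}

\begin{proof}
Let $d_\omega=\operatorname{dist}_{\tilde g}(\cdot,\gamma_\omega)$. For each $\omega$, Jensen's inequality gives
\[
\int_\O u\log u\,d\mu\ge-\frac z2\int_\O d_\omega^2\,u\,d\mu-\log\int_\O e^{-zd_\omega^2/2}\,d\mu .
\]
The density of $\mu$ with respect to the volume of $\tilde g$ is $V^{-1}\sn^\kappa r$. The segments are minimizing geodesics of $g$, and $\tilde g$ is continuous. Hence, uniformly in $\omega$,
\[
\int_\O e^{-zd_\omega^2/2}\,d\mu\le(2\pi/z)^{\frac{n-1}2}\big(V_0/V+o(1)\big).
\]

Start the diffusion generated by $L$ at an interior point of $\gamma_\omega$. Its displacement at time $\tau$, divided by $\sqrt{2\tau}$, converges to a standard Gaussian vector as $\tau\to0$, with uniformly bounded fourth moments. So $\tau^{-1}\<d_\omega^2\>_\tau$ is bounded and tends to $2(n-1)$. By Lemma~\ref{lem-T}(1), $z\<d_\omega^2\>\to n-1$. Thus
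\[
\<\log u\>\ge\log(V/V_0)-\tfrac{n-1}2\log(2\pi e/z)-o(1).
\]
By Laplace's method, $\bar K-\log\bar U=\log|\Sph|-\frac{n-1}2\log(2\pi e/z)+o(1)$. The lemma follows.
\end{proof}

On each segment define $\chi=\varpi^{-1}\int_{-\infty}^sb\varpi\,ds$. Then $0\le\chi\le1$, and
\begin{equation}\label{ibp2}
\int_\O(\chi\vp_s+b\vp)\,d\mu=0\qquad\text{if }\vp|_\S=0 .
\end{equation}
Take $\vp=\int_s^0(1-\chi)\,ds$ and subtract \eqref{ibp2} from \eqref{ibp}. This gives $\|1-\chi\|^2=\int\vp\,dD$, and then \eqref{hardy} yields
\begin{equation}\label{chi}
\|1-\chi\|^2\le\min\big(1,D(\O)/\beta\big)\le\vt_1 .
\end{equation}

Let $S=\n^2f+K(\tilde g-ds^2)$, so that $S(\n s,\n s)=f_{ss}$. We introduce four nonnegative functions of $y$, all of which vanish on the model:
\begin{align*}
\cal S&=\<|S|^2+|\n K-\n f|^2\>,&\cal G&=\frac1\kappa\int b\,[|\n f|^2]\,dD,\\
\cal F&=\<f_s^2\>,&\cal R&=\<(1-\chi)^2(K^\circ)^2\>.
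\end{align*}

\begin{prop}\label{prop-key}
There is an absolute constant $c_1>0$ such that
\begin{equation}\label{key}
\log\frac V{V_0|\Sph|}+c_1\int_\R(\cal S+\cal G)\,\frac{dy}{\ell^2}\le C\int_\R\Big(\frac{\cal F}\ell+\frac{\cal R}{\ell^2}\Big)dy<\infty .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Finiteness.} By convexity, $\cal F\le\E_yF(T)$. The function $F$ is integrable at $0$ by Proposition~\ref{prop-radial}, and it decays exponentially at infinity. So $\int\cal F\,dy/\ell<\infty$ by \eqref{occ}. Next, $\cal R\lesssim\ell$ by \eqref{mom2}. Since $u_y=\E_y((u_T-1)\Xi)$, we also have
\begin{equation}\label{K1}
[|K^\circ|](x)\lesssim\sqrt M\,\Big(\E_y\|u_T(\cdot,x)-1\|^2_{L^1(\lambda)}\Big)^{1/2}.
\end{equation}
As $y\to-\infty$ this decays exponentially, uniformly in $x$, with constants depending on $\O$. By interpolation with \eqref{mom2}, so does $\cal R$.

\smallskip
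\noindent\emph{Step 2. Bochner's formula.} Let $\cal A=z^{-2}\cal B$ and $\Theta=z^{-2}(K^2+|\n f|^2)$. Direct computation gives
\[
\cal B\<\log u\>=\<(K^\circ)^2+|\n f|^2\>,\qquad \cal B(\bar K-\log\bar U)=z^2-\bar K^2 .
\]
Hence $\cal A\Psi=\<\Theta\>-1$. Let $\hat L=z^{-2}(\p_y^2+\kappa\p_y+L)$. By \eqref{eqU}, $\hat LU=U$ and $\hat Lf=1-\Theta$. Bochner's formula for $\hat L$ reads
\begin{align*}
\frac{z^4}{2U}(\hat L-1)(U\Theta)={}&(K_y-K)^2+2|\n K-\n f|^2+|\n^2f|^2+2KLf+(n-1)K^2\\
&+\Ric_L(\n f,\n f)-\kappa|\n f|^2 .
\end{align*}
Since $Lf=\tr\n^2f+bf_s$,
\[
|\n^2f|^2+2KLf+(n-1)K^2=|S|^2+2K(f_{ss}+bf_s).
\]
On $\S$ we have $\p_\nu(U\Theta)=-2z^{-2}U\tilde h(\n f,\n f)\le0$. Integrating in $x$ and $\omega$ and using \eqref{ric}, we obtain
\[
\tfrac12z^4\cal A^2\Psi\ge\<|S|^2+2|\n K-\n f|^2\>+\cal G-\kappa\cal F+2\<K(f_{ss}+bf_s)\>.
\]

Put $\cal F_\chi=\<\chi f_s^2\>$, so that $\bar U^{-1}\p_y(\bar U\cal F_\chi)=\<\chi(Kf_s^2+2K_sf_s)\>$. Applying \eqref{ibp2} to $\vp=Kf_su$ gives
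\[
\<K(f_{ss}+bf_s)\>=\<(1-\chi)Kf_{ss}\>+\<\chi K_sf_s\>-\bar U^{-1}\p_y(\bar U\cal F_\chi).
\]
We have $2K_sf_s\ge-\frac12(K_s-f_s)^2$. Writing $K=\bar K+K^\circ$ and using \eqref{means},
\[
2\<(1-\chi)Kf_{ss}\>\ge-2\bar K\cal F-\tfrac12\<f_{ss}^2\>-2\cal R .
\]
Altogether,
\begin{equation}\label{diff}
z^4\cal A^2\Psi\ge\cal S+2\cal G-2B\cal F-4\cal R-4\bar U^{-1}\p_y(\bar U\cal F_\chi).
\end{equation}

\smallskip
\noindent\emph{Step 3. Integration in $z$.} On radial functions on $\R^n$ we have $\cal A=\bar U^{-1}(\Delta_{\R^n}-1)\bar U$. Its heat kernel from the origin, with respect to $dz$, is
\[
q_t(z)=|\Sph|\,z^{n-1}\,\bar U\,(4\pi t)^{-n/2}e^{-t-z^2/4t}.
\]
This is the probability density of the length of a Gaussian vector with mean $2te_1$ and covariance $2t\,\mathrm{Id}$. Let $\Phi(t)=\int\Psi q_t\,dz$. Then $\Phi(0+)=0$, while at infinity $\Phi=O(\log t)$ and $\liminf\Phi\ge\liminf\Psi$.

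Multiply \eqref{diff} by $z^{-4}q_t$ and integrate by parts in $z$. Cutoffs at $0$ and $\infty$ can be removed, because $n>4$ and the functions $\Psi$, $\cal F$, $\cal R$ are bounded near $z=0$ and grow at most polynomially. The last term of \eqref{diff} contributes
\[
4\int z^{-4}\Big(n-4-\frac{z^2}{2t}\Big)\cal F_\chi\,q_t\,dz\ge-\frac2t\int z^{-2}\cal F\,q_t\,dz .
\]
Therefore
\[
t\Phi''(t)\ge t\int z^{-4}(\cal S+2\cal G-2B\cal F-4\cal R)\,q_t\,dz-2\int z^{-2}\cal F\,q_t\,dz .
\]

Now integrate in $t$. Since $\Phi(0+)=0$, we have $t\Phi'(t)\to0$ along a sequence $t\to0$. The formula for the Green function gives $z^{-1}\int_0^\infty q_t\,dt=w_1$. With $w_2=z^{-3}\int_0^\infty tq_t\,dt$, we get
\[
\limsup_{t\to\infty}\,(\Phi-t\Phi')\le\Gamma:=\int_\R\big(2\cal Fw_1+(2B\cal F+4\cal R-\cal S-2\cal G)w_2\big)\,dy .
\]
For any $\Gamma'>\Gamma$, the function $(\Phi-\Gamma')/t$ is eventually increasing and tends to $0$, so it is eventually nonpositive. Hence $\liminf\Psi\le\Gamma$.

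By Lemma~\ref{lem-limit}, it remains to show that $w_2\asymp\ell^{-2}$. We have $w_2=w_1\bar t/z^2$, where $\bar t$ is the mean of $t$ for the weight $\varrho=t^{-n/2}e^{-t-z^2/4t}$. The identities $\int(t\varrho)'dt=\int(t^2\varrho)'dt=0$ and Jensen's inequality give
\[
\bar t^{\,2}+(\tfrac n2-2)\,\bar t\le z^2/4\le\bar t^{\,2}+\tfrac n2\,\bar t .
\]
So $\bar t\asymp z^2/\ell$, as required.
\end{proof}

\section{Proofs of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec5}

We estimate the two integrals in \eqref{key}, beginning with the errors.

\begin{lem}\label{lem-err}
Suppose that $\cal H\ge|\Sph|$, and let $2n/\beta^2\le\ve\le1$. Then
\[
\int_\R\Big(\frac{\cal F}\ell+\frac{\cal R}{\ell^2}\Big)dy\lesssim\ve\int_\R\cal S\,\frac{dy}{\ell^2}+\frac1\ve\log(1+\vt).
\]
\end{lem}

\begin{proof}
\emph{The term $\cal F$.} Let $\eta$ be $f_s$ truncated at $\pm\beta/4$, and let $\cal F^*=\<(|f_s|-\beta/4)_+^2\>$. Since $\eta=0$ on $\S$, \eqref{ibp} applied to $\eta^2u$ gives
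\[
\beta\<\eta^2\>\le2\<|\eta|\,|f_{ss}|\>+\<\eta^2|f_s|\>\le2\<\eta^2\>^{1/2}\cal S^{1/2}+\tfrac\beta2\<\eta^2\>+\tfrac\beta4\cal F^* .
\]
Hence $\cal F\lesssim\beta^{-2}\cal S+\cal F^*$. By convexity, $\cal F^*\le\E_yF^*(T)$. So \eqref{occ} and Proposition~\ref{prop-radial} give
\[
\int_{\{\ell\le\ve\beta^2\}}\cal F\,\frac{dy}\ell\lesssim\ve\int_\R\cal S\,\frac{dy}{\ell^2}+\log(1+\vt).
\]
On the complement, $z\ge\ve\beta^2/2$. There we use $\cal F\le\E_yF(T)$ and distinguish whether $T\le\beta^{-2}$:
\[
\int_{\{\ell>\ve\beta^2\}}\cal F\,\frac{dy}\ell\lesssim\int_0^{\beta^{-2}}F\,d\tau+\frac{\vt_1\beta^2}{\ve\beta^2}\lesssim\frac1\ve\log(1+\vt).
\]

\emph{The term $\cal R$.} By \eqref{mom2} and \eqref{chi}, $\cal R\lesssim\vt_1M$. Hence
\[
\int_{-4n^3}^\infty\cal R\,\frac{dy}{\ell^2}\lesssim\vt_1\frac{\log n}n .
\]
Now let $y\le-4n^3$. Let $\hat K$ be $K^\circ$ truncated at $\pm1$, and put $w=[\hat K^2]^{1/2}$. Then
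\[
[(K^\circ)^2]\le w^2+[(K^\circ)^4]\le w^2+Cn^2/y^2,\qquad |w_s|\le[K_s^2]^{1/2}+[f_s^2]^{1/2}.
\]
By \eqref{hardy}, $\|w-w\circ\pi\|^2\lesssim\beta^{-2}(\cal S+\cal F)$. On $\S$, we combine \eqref{K1}, \eqref{mix} and Lemma~\ref{lem-T}(1) to get
\[
w^2\le[|K^\circ|]\lesssim e^{n^2/2+y/4n}\le e^{y/8n}.
\]
Together with \eqref{chi}, this gives
\[
\cal R\lesssim\vt_1\big(n^2y^{-2}+e^{y/8n}\big)+\beta^{-2}(\cal S+\cal F).
\]
The integral of the first term over $y\le-4n^3$ is $\lesssim\vt_1$. Since $\beta^{-2}\le\ve$ and $\cal F$ has already been estimated, the lemma follows.
\end{proof}

The next lemma extracts the gain due to the measure $D$.

\begin{lem}\label{lem-gain}
For $n\le z\le2n$ we have $\cal S+\cal G\gtrsim n^2\Lambda\vt_1$. Consequently
\[
\int_\R(\cal S+\cal G)\,\frac{dy}{\ell^2}\gtrsim\Lambda\vt_1 .
\]
\end{lem}

\begin{proof}
Define three functions on $\O$ by
\[
I=[|\n f|^2],\qquad\delta=[|S|^2]^{1/2},\qquad\vp=(1-8I/n^2)_+ .
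\]
By \eqref{means} and \eqref{Kbar}, $[\tr S]=(n-1)\bar K-I\ge n^2/4-I$. So $\delta^2\gtrsim n^3$ wherever $\vp>0$. Next, for a unit vector $\xi$ with component $\xi^\top$ orthogonal to $\n s$,
\[
\xi\cdot\n I=2[S(\xi,\n f)]-2[K^\circ\,\xi^\top\!\cdot\n f]+[|\n f|^2\,\xi\cdot\n f].
\]
By \eqref{mom2}, $[|\n f|^4]\lesssim n^4$, and hence $|\n I|\lesssim n\delta+n^{5/2}$. It follows that $|\n\vp|^2+n\vp^2\lesssim\delta^2/n^2$ almost everywhere. Also $I\ge n^2(1-\vp)^2/8$. Therefore
\[
\frac{\cal S+\cal G}{n^2}\gtrsim N:=\|\n\vp\|^2+n\|\vp\|^2+\frac1\kappa\int b\,(1-\vp)^2\,dD .
\]

We finish with Lemma~\ref{lem-trace}. If $\vp_\S\ge1/2$, then
\[
\Lambda/4\le2\Lambda\|\vp\|^2+2\Lambda\|\vp-\vp_\S\|^2\lesssim N .
\]
If $\vp_\S<1/2$, then, since $\kappa^{-1}\int b\,dD=\Lambda\vt$,
\[
\frac{\Lambda\vt}4\le\frac2\kappa\int b\,\big((1-\vp)^2+(\vp-\vp_\S)^2\big)\,dD\lesssim N.\qedhere
\]
\end{proof}

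\begin{proof}[Proof of Theorem~\ref{thm1}]
Equality holds for $\mathbb B_{k,c}$. Suppose that $\O$ is not isometric to it and that $\cal H\ge|\Sph|$. Fix an absolute $\ve>0$ so small that, when Lemma~\ref{lem-err} is inserted in \eqref{key}, the term containing $\cal S$ is at most half of the integral term on the left. That term is finite by Proposition~\ref{prop-key}. The condition $\ve\ge2n/\beta^2$ holds once $C_0$ is large. Using also \eqref{HV} and Lemma~\ref{lem-gain}, we obtain
\[
0\le\log\frac{\cal H}{|\Sph|}\le C\log(1+\vt)-c_2\Lambda\vt_1
\]
with an absolute constant $c_2>0$. By Lemma~\ref{lem-rough}, $\vt\le32n^5$, so $\log(1+\vt)\lesssim\vt_1\log n$. Since $\vt_1>0$, we conclude that $\Lambda\lesssim\log n$. This contradicts \eqref{range} when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For $k=1$, condition \eqref{range} holds as soon as $n\ge2C_0\log n$ and $nc^2\ge2C_0\log n$. The model $\mathbb B_{1,c}$ is the cap of radius $\operatorname{arccot}c$.
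\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
With the normalization $k+c^2=1$, we have $|\S|\le\cal H<|\Sph|$. Since $j\le1$, it follows that $|\O|\le|\S|\int_0^R\sn^{n-1}r\,dr<|\mathbb B_{k,c}|$. Finally, by \eqref{weyl},
\[
\lim_{j\to\infty}\frac{\sigma_j(\O)}{\sigma_j(\mathbb B_{k,c})}=\Big(\frac{|\Sph|}{|\S|}\Big)^{1/(n-1)}>1.\qedhere
\]
\end{proof}

\end{document}
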